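\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumptions}{The Assumptions}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\post}{\operatorname{post}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\newcommand{\CdimAR}{\operatorname{Cdim}_{AR}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\X}{\mathbf{X}}
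\newcommand{\E}{\mathbf{E}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Arcs}{\mathcal{A}}

\begin{document}
\title[Conformal Dimension and Duality]{Conformal Dimension and Duality for Expanding Thurston Maps with Periodic Critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Collapsing the Fatou components of a postcritically-finite rational map with a Sierpi\'nski carpet Julia set $J$ produces an expanding Thurston map with periodic critical points. We prove that the conformal dimension $p$ of its visual sphere and the Ahlfors regular conformal dimension $q$ of $J$ satisfy $1/p+1/q\leq 1$, with equality if the map has no periodic curve. In general, $p$ is conjugate to a critical exponent for discrete capacities. It follows that an expanding Thurston map equivalent to a rational map has a visual sphere of conformal dimension $2$ if and only if it is asymptotically $h$-expansive, and that this dimension is unbounded already in degree $4$. We also obtain a formula of Bowen type for the conformal dimension of the visual sphere of every expanding Thurston map.
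\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An expanding dynamical system imposes a geometry on its phase space, in which two points are close when their orbits stay together for a long time. The resulting metrics are not unique, but their quasisymmetry class is. So one looks for quasisymmetric invariants and asks what they say about the dynamics. The best known of them is the \emph{conformal dimension} $\Cdim(Z)$, which goes back to P.~Pansu \cite{Pa89}. It is the infimum of the Hausdorff dimensions of the metric spaces quasisymmetrically equivalent to $Z$. Allowing only Ahlfors regular spaces gives the \emph{Ahlfors regular conformal dimension} $\CdimAR(Z)$.

We are concerned with \emph{expanding Thurston maps} $f\colon S^2\to S^2$ and their \emph{visual metrics} $d$; see Section~\ref{sctThurston} for definitions. M.~Bonk and D.~Meyer \cite{BM17}, and P.~Ha\"issinsky and K.~Pilgrim \cite{HP09}, showed that $f$ is conjugate to a rational map exactly when the \emph{visual sphere} $(S^2,d)$ is quasisymmetric to the round sphere. For maps without periodic critical points, a conjecture of M.~Bonk, L.~Geyer, and K.~Pilgrim predicts that the excess of $\CdimAR(S^2,d)$ over $2$ is determined by the Thurston obstructions of $f$, apart from maps covered by torus endomorphisms. See \cite{HP08}, where the lower bound is proved.

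Periodic critical points divide the theory in two. On the dynamical side, Z.~Li \cite{Li15} proved that $f$ is asymptotically $h$-expansive if and only if it has none. On the metric side, their presence makes the visual sphere non-doubling \cite[Chapter~18]{BM17}. No Ahlfors regular metric is then available, and the usual descriptions of conformal dimension by combinatorial moduli \cite{KL04, BK13, CP13, EB24} do not apply. The number $\Cdim(S^2,d)$ is still finite, and the purpose of this paper is to determine it.

The basic examples come from complex dynamics. Let $R$ be a postcritically-finite rational map whose Julia set is a Sierpi\'nski carpet; we call $R$ a \emph{carpet map}. If the closure of each Fatou component is collapsed to a point, then $R$ descends to an expanding Thurston map, its \emph{expanding quotient} \cite{GHMZ18}. Up to conjugacy, these quotients are precisely the expanding Thurston maps that have a periodic critical point and are Thurston equivalent to a rational map (see \cite{GZZ17} and \cite[Theorem~11.1]{BM17}). They are unobstructed, so one might expect their visual spheres to have conformal dimension $2$. This never happens. The dimension is instead governed by the Julia set, through a duality.

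A Jordan curve in $S^2\setminus\post f$ is \emph{essential} if each of its sides contains at least two postcritical points. An essential curve $\gamma$ is \emph{periodic} if it is isotopic rel.\ $\post f$ to a component of $f^{-n}(\gamma)$ for some $n\in\N$.

\begin{theorem}\label{thmDuality}
Let $R$ be a carpet map with Julia set $J$, let $f$ be its expanding quotient, and let $d$ be a visual metric for $f$. Then
\begin{equation}\label{eqDuality}
\frac{1}{\Cdim(S^2,d)}+\frac{1}{\CdimAR(J)}\leq 1 .
\end{equation}
Equality holds if $f$ has no periodic curve, and in particular if $R$ has three postcritical points.
\end{theorem}

The last case includes the map given by barycentric subdivision. Informally, a Fatou component is an insulator for curves in $J$, which must go around it. It is a perfect conductor for curves in the quotient, which cross it at no cost. Planar duality exchanges insulators with conductors, and an exponent with its H\"older conjugate.

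There is an exact formula without any hypothesis on curves. Pass to an iterate of $f$ with an invariant Jordan curve containing $\post f$, and let $\X^n$ and $\E^n$ be the sets of $n$-tiles and $n$-edges. For $u\colon\X^n\to\R$ and $e\in\E^n$, let $|\nabla u(e)|$ be the absolute difference of the values of $u$ on the two $n$-tiles containing $e$. For disjoint closed Jordan regions $A_0,A_1\subseteq S^2$ and large $n$, put
\[
\capa_n^q(A_0,A_1)=\min_u \sum_{e\in\E^n}|\nabla u(e)|^q ,
\]
where $u=i$ on the $n$-tiles meeting $A_i$, for $i\in\{0,1\}$. Let $q_0(f)$ be the infimum of all $q>1$ for which this sequence is bounded for \emph{some} pair $A_0,A_1$.

\begin{theorem}\label{thmCapacity}
Let $R$, $J$, $f$, $d$ be as in Theorem~\ref{thmDuality}. Then $1<q_0(f)\leq\CdimAR(J)<2$, and
\[
\Cdim(S^2,d)=\frac{q_0(f)}{q_0(f)-1}.
\]
\end{theorem}

As a first consequence, the dichotomy found in \cite{Li15} can be read off from the conformal dimension.

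\begin{cor}\label{corDichotomy}
Let $f$ be an expanding Thurston map that is Thurston equivalent to a rational map, and let $d$ be a visual metric for $f$. Then $\Cdim(S^2,d)=2$ if and only if $f$ is asymptotically $h$-expansive.
\end{cor}

Failure of the doubling property alone does not force this behavior. J.~Miller and Y.~Tian \cite{MT26} proved that the Brownian sphere has conformal dimension $2$.

Inequality (\ref{eqDuality}) turns an upper bound for either dimension into a lower bound for the other. The upper bounds of K.~Pilgrim and D.~Thurston \cite{PT21} for Julia sets give the next corollary. Visual metrics give the one after it.

\begin{cor}\label{corUnbounded}
There are expanding Thurston maps of degree $4$, each Thurston equivalent to a rational map, whose visual spheres have arbitrarily large conformal dimension.
\end{cor}

\begin{cor}\label{corJulia}
Let $R$ be a carpet map with Julia set $J$, and let $\Lambda_0$ be the combinatorial expansion factor of its expanding quotient. Then
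\[
\CdimAR(J)\geq \frac{\log(\deg R)}{\log(\deg R)-\log\Lambda_0}.
\]
\end{cor}

Our access to non-doubling spheres is through the thermodynamical formalism. Let $f$ be any expanding Thurston map, $d$ a visual metric with expansion factor $\Lambda$, and $F=f^n$ an iterate. For $x\neq y$, let $k(x,y)$ be the largest $k\in\N_0$ with $d(x,y)\leq\Lambda^{-nk}\diam_d S^2$. We call a negative H\"older continuous potential $\phi$ on $(S^2,d)$ \emph{metrizable for $F$} if there is a metric $\varrho$ on $S^2$ with
\begin{equation}\label{eqMetrizable}
\varrho(x,y)\asymp \exp\bigl(S_{k(x,y)}\phi(x)\bigr),\qquad\text{where } S_k\phi=\sum_{i=0}^{k-1}\phi\circ F^i .
\end{equation}
Let $s(F,\phi)$ be the unique root of Bowen's equation $P(F,s\phi)=0$, where $P$ is the topological pressure.

\begin{theorem}\label{thmBowen}
Let $f$ be an expanding Thurston map and $d$ a visual metric for $f$. Then $\Cdim(S^2,d)=\inf s(F,\phi)$, where $F$ ranges over the iterates of $f$ and $\phi$ over the potentials that are metrizable for $F$.
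\end{theorem}

We prove this by identifying both sides with the critical exponent of a combinatorial modulus.

Several ideas are taken from earlier work. Building metrics from admissible weights, and curve families from limits of extremal ones, goes back to S.~Keith and T.~Laakso \cite{KL04}; see also \cite{BK13, CP13}. Lower bounds from curve families are due to P.~Pansu \cite{Pa89}. For quasiself-similar spaces, S.~Eriksson-Bique \cite{EB24} showed that the same critical exponent computes $\Cdim$. The duality between conjugate exponents on a finite planar graph and its dual is classical. It was used by J.~Kwapisz \cite{Kw20} to estimate the conformal dimension of the standard carpet, and with exponent $2$ in \cite{KBPT15} for barycentric subdivision. Invariant decompositions attached to a critical exponent appear in \cite{BK13, BK15, HP14}. To our knowledge, the resulting relation between the conformal dimensions of a Julia set and a visual sphere is new.

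Two natural questions are left open here.

\begin{question}
For which carpet maps with a periodic curve is the inequality (\ref{eqDuality}) strict?
\end{question}

\begin{question}
When equality holds, is one of the two conformal dimensions attained if and only if the other one is?
\end{question}

The paper is organized as follows. Section~\ref{sctNotation} fixes notation, Section~\ref{sctThurston} records the known results that we use, and Section~\ref{sctAssumptions} states our standing hypotheses.

Section~\ref{sctCdim} treats arbitrary expanding Thurston maps. The number of tiles at a vertex may be unbounded, so we work with the \emph{cores} of tiles, obtained by removing their corners. If the combinatorial $p$-modulus becomes small, we construct a metrizable potential. If it does not, we construct a random curve of finite energy with respect to the conjugate exponent. This gives Theorem~\ref{thmBowen}.

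Section~\ref{sctDuality} treats carpet maps. We show that the random curve must pass through vertices. Two independent copies of it then separate the sphere, which yields Theorem~\ref{thmCapacity}. In the absence of periodic curves, the images and preimages of this separating set cut the sphere into small pieces. Their hitting probabilities are admissible weights for curves in $J$, and this gives the equality in Theorem~\ref{thmDuality}.

\section{Notation}\label{sctNotation}

We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. The Riemann sphere $\Chat$ carries the spherical metric. For $p>1$, the conjugate exponent is $p'=p/(p-1)$, and $\|\cdot\|_p$ is the $\ell^p$-norm on a finite set. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to multiplicative constants that do not depend on the points, cells, and levels involved. The letters $C$ and $c$ denote such constants.

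A \emph{continuum} is a compact connected set, and a \emph{Peano continuum} is a locally connected one. We often identify a curve with its image. A \emph{random compact set} is a random variable with values in the space of nonempty compact subsets of $S^2$, with the Hausdorff topology.

Two metrics $d$ and $\varrho$ on a set are \emph{quasisymmetrically equivalent} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $\varrho(x,y)\leq\omega(t)\varrho(x,z)$. On a continuum, such metrics have the following properties \cite[Proposition~10.8 and Corollary~11.5]{He01}.
\begin{enumerate}
\item[(Q1)] If $A\subseteq B$ and $\diam_d B\lesssim\diam_d A$, then $\diam_\varrho B\lesssim\diam_\varrho A$.
\item[(Q2)] $\varrho\lesssim d^{\,a}$ for some $a>0$.
\end{enumerate}
A compact metric space is \emph{Ahlfors $Q$-regular} if it carries a measure for which balls of radius $r$ have measure $\asymp r^Q$, for $r$ up to the diameter.

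\section{Thurston maps}\label{sctThurston}

Our reference for this material is \cite{BM17}; the notation is that of \cite{Li15}. A \emph{Thurston map} is a branched covering $f\colon S^2\to S^2$ of degree at least $2$ whose postcritical set $\post f$ is finite. A Jordan curve $\CC\supseteq\post f$ gives a cell decomposition of $S^2$ with vertex set $\post f$ and two tiles. Its preimage under $f^n$ is a cell decomposition whose sets of \emph{$n$-tiles}, \emph{$n$-edges}, and \emph{$n$-vertices} are denoted by $\X^n$, $\E^n$, and $\V^n$. The map $f^k$ sends each $(n+k)$-cell homeomorphically onto an $n$-cell. We have $\V^n\subseteq\V^{n+1}$, and we put $\V=\bigcup_n\V^n$.

The \emph{$n$-flower} $W^n(v)$ of $v\in\V^n$ is the union of the interiors of the $n$-cells containing $v$. It is open and connected, and every $n$-tile meeting it contains $v$. The components of $f^{-k}(W^n(v))$ are the flowers $W^{n+k}(w)$ with $f^k(w)=v$. If $f(\CC)\subseteq\CC$, then each $(n+1)$-tile lies in an $n$-tile, and $W^{n+1}(v)\subseteq W^n(v)$.

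The map $f$ is \emph{expanding} if the diameters of the $n$-tiles tend to $0$ uniformly. In this case $\card(\post f)\geq3$, and $f$ has \emph{visual metrics}, each with an \emph{expansion factor} $\Lambda>1$. Any two of them are quasisymmetrically equivalent, and they are also visual metrics for the iterates of $f$. The supremum of their expansion factors is the \emph{combinatorial expansion factor} $\Lambda_0$ \cite[Chapters~8 and~16]{BM17}.

\begin{lemma}\label{lmVisual}
Let $f$ be an expanding Thurston map, $\CC\supseteq\post f$ a Jordan curve, and $d$ a visual metric with expansion factor $\Lambda$. There is $\delta_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Each $n$-tile has diameter $\lesssim\Lambda^{-n}$, and disjoint $n$-tiles have distance $\gtrsim\Lambda^{-n}$.
\item[(ii)] $d(f^n(x),f^n(y))\lesssim\Lambda^n d(x,y)$ for all $x,y\in S^2$.
\item[(iii)] If $K$ is connected and $\diam_d f^n(K)<\delta_0$, then $\diam_d K\lesssim\Lambda^{-n}$.
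\item[(iv)] If $U\neq\emptyset$ is open, then $f^n(U)=S^2$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (iv), see \cite[Proposition~8.4 and Lemma~6.6]{BM17}. By (i), distinct points $x,y$ lie in intersecting $k$-tiles for some $k$ with $\Lambda^{-k}\asymp d(x,y)$. If $k\geq n$, their images lie in intersecting $(k-n)$-tiles, which gives (ii); if $k<n$, then (ii) is trivial. For (iii), let $\delta_0$ be a Lebesgue number of the cover by $0$-flowers. Then $K$ lies in an $n$-flower.
\end{proof}

For an expanding Thurston map $F$, a H\"older continuous potential $\phi$, and any $x\in S^2$, we have by \cite[Proposition~6.7]{Li15}
\begin{equation}\label{eqPressure}
P(F,\phi)=\lim_{k\to\infty}\frac1k\log\sum_{y\in F^{-k}(x)}\deg_{F^k}(y)\exp(S_k\phi(y)).
\end{equation}

Now let $R$ be a carpet map with Julia set $J$. We recall some facts from \cite{GHMZ18}. The Fatou components are Jordan domains with pairwise disjoint closures, and only finitely many have diameter above any given positive number. In B\"ottcher coordinates, which extend to the closures, $R$ maps each Fatou component onto its image by a power map.

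\begin{theorem}[Y.~Gao, P.~Ha\"issinsky, D.~Meyer, and J.~Zeng]\label{thmQuotient}
The space obtained from $\Chat$ by collapsing the closure of each Fatou component of $R$ is a sphere $S^2$. If $\pi\colon\Chat\to S^2$ is the quotient map, then $\pi\circ R=f\circ\pi$ for an expanding Thurston map $f$.
\end{theorem}

Preimages of connected sets under $\pi$ are connected. No postcritical point of $R$ lies on the boundary of a Fatou component, and $\pi$ maps $\post R$ bijectively onto $\post f$. All nontrivial fibers of $\pi$ lie over $\V$. Hence $\pi^{-1}$ restricts to a topological embedding of $S^2\setminus\V$ into $J$.

The following are standard consequences of the expansion of the orbifold metric and of Koebe's distortion theorem; see \cite[\S19]{Mi06} and \cite[Section~2]{GHMZ18}. There are $r>0$ and $\theta\in(0,1)$ with these properties.
\begin{enumerate}
\item[(R1)] A disk $D$ of radius at most $r$ centered in $J$ contains at most one point of $\post R$. Each component of $R^{-n}(D)$ is a topological disk of diameter $\lesssim\theta^n$, on which $R^n$ has degree at most $C$.
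\item[(R2)] Let $E$ be a compact subset of a simply connected domain $\Omega\subseteq\Chat\setminus\post R$. As $g$ ranges over the branches of $R^{-n}$ on $\Omega$, we have $\diam g(E)\lesssim\theta^n$ and $\sum_g(\diam g(E))^2\lesssim1$, with constants depending on $E$ and $\Omega$.
\end{enumerate}
Moreover, $J$ is Ahlfors regular of dimension less than $2$ (see \cite{Ur94} and \cite[Section~4.2]{HP09}). So $\CdimAR(J)<2$.

Fix a finite cover $\UU_0$ of $J$ by open disks of radius $r/4$ centered in $J$. Let $\UU_n$ consist of the components of $R^{-n}(U)$ for $U\in\UU_0$. For a family $\Gamma$ of curves in $J$, call $\rho\colon\UU_n\to[0,\infty)$ \emph{admissible} if $\sum_{U\cap\gamma\neq\emptyset}\rho(U)\geq1$ for all $\gamma\in\Gamma$. Let $m_n^q(\Gamma)$ be the minimum of $\|\rho\|_q$ over admissible $\rho$. This quantity is subadditive in $\Gamma$ and nonincreasing in $q$. Let $\Gamma_\eta$ be the family of curves in $J$ of spherical diameter at least $\eta$.

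\begin{theorem}[S.~Keith and B.~Kleiner; M.~Carrasco Piaggio]\label{thmCriterion}
If $m_n^q(\Gamma_\eta)\to0$ as $n\to\infty$ for every $\eta>0$, then $\CdimAR(J)\leq q$.
\end{theorem}

See \cite[Sections~1 and~3]{CP13}, which includes Julia sets of semihyperbolic rational maps, and also \cite[Section~3]{BK13}. These references use covers by balls of a common radius. There is a metric on $J$, quasisymmetrically equivalent to the spherical one, in which the traces of the sets in $\UU_n$ are comparable to balls of radius $e^{-cn}$ \cite[Chapter~3 and Section~4.2]{HP09}. So the two kinds of covers give comparable moduli.

\section{The Assumptions}\label{sctAssumptions}

The following hypotheses are in force in Sections~\ref{sctCdim} and~\ref{sctDuality}.

\begin{assumptions}\quad
\begin{enumerate}
\item $f\colon S^2\to S^2$ is an expanding Thurston map.
\item $\CC$ is a Jordan curve with $\post f\subseteq\CC$ and $f(\CC)\subseteq\CC$.
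\item $d$ is a visual metric for $f$ with expansion factor $\Lambda$.
\end{enumerate}
\end{assumptions}

Every sufficiently high iterate of an expanding Thurston map has a curve as in (2) \cite[Theorem~15.1]{BM17}. Passing to an iterate preserves visual metrics, Julia sets, and the absence of periodic curves. So (2) is no restriction in the proofs of our theorems. Diameters and distances in $S^2$ refer to $d$ unless another metric is indicated.

\section{Conformal dimension of visual spheres}\label{sctCdim}

\subsection{Basic concepts}\label{subsctConcepts}

Choose a point outside $\V$ in the interior of each $0$-tile. For each $0$-edge $e$, join these two points by an arc $e^*$ that meets $\CC$ only once, in the interior of $e$. Since $\V$ is countable, we can choose these arcs to miss $\V$ and to be disjoint except for their endpoints. Let $G^0$ be their union. Then $G^n=f^{-n}(G^0)$ is a graph with one vertex $x_X$ in each $n$-tile $X$ and one edge $e^*$ across each $n$-edge $e$. It misses $\V$, and its vertices have degree $\card(\post f)$.

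Fix $\kappa\in\N$ so large that the closed flowers $\overline{W}^\kappa(v)$, $v\in\V^1$, are pairwise disjoint, and $\overline{W}^\kappa(v)\subseteq W^0(v)\setminus G^0$ for $v\in\V^0$. Put
\[
O^n=\bigcup_{v\in\V^n}W^{n+\kappa}(v)=f^{-n}(O^0).
\]
By pulling back, $\overline{W}^{n+\kappa}(v)\subseteq W^n(v)$ for $v\in\V^n$, and these closed flowers are pairwise disjoint. The \emph{core} of an $n$-tile $X$ is the compact set $Z_X=X\setminus O^n$. Each edge $e^*$ of $G^n$ lies in the union of the cores of the two $n$-tiles containing $e$.

For a $0$-tile $X$, attach to $X\setminus\post f$ a thin lune along each $0$-edge. This gives a Jordan domain $D_X$ with $X\setminus\post f\subseteq D_X\subseteq S^2\setminus\post f$. For an $n$-tile $X$, let $D_X$ be the component of $f^{-n}(D_{f^n(X)})$ containing $X\setminus\V^n$. The map $f^n$ is a homeomorphism on $D_X$. The domain $D_X$ lies in the union of $X$ and the $n$-tiles sharing an edge with $X$, so $\diam D_X\lesssim\Lambda^{-n}$. Distinct $n$-tiles with the same image have disjoint domains. Therefore
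\begin{equation}\label{eqOverlap}
\text{each point lies in at most two of the sets } D_X,\ X\in\X^n .
\end{equation}
This property will replace the doubling condition.

Fix any $\delta\in(0,\delta_0)$ so small that the closed $3\delta$-neighborhood of $Z_X$ lies in $D_X$ for both $0$-tiles $X$. For $X\in\X^n$ and $t\leq3\delta$, put
\[
N_X(t)=\{x\in D_X \mid d(f^n(x),Z_{f^n(X)})<t\},
\]
and define the compact set $\overline N_X(t)$ in the same way with $\leq$.

Let $\Arcs_n$ be the set of arcs of diameter at least $\delta/2$ that are unions of $n$-edges. It is nonempty for large $n$. For $p>1$, define
\[
M_n(p)=\min\Bigl\{\|\rho\|_p \Bigm| \rho\colon\E^n\to[0,\infty),\ \sum_{e\subseteq\alpha}\rho(e)\geq1 \text{ for all }\alpha\in\Arcs_n\Bigr\}.
\]

\begin{definition}\label{defEnergy}
Let $q>1$. A random compact set $K$ has \emph{finite $q$-energy} if
\[
\sup_{k\in\N_0}\ \sum_{X\in\X^k}\Prob(K\cap Z_X\neq\emptyset)^q<\infty .
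\]
\end{definition}

\subsection{Technical lemmas}

\begin{lemma}\label{lmStable}
Finiteness of the $q$-energy is preserved under finite unions, under conditioning on an event of positive probability, and under the maps $K\mapsto f(K)$ and $K\mapsto f^{-1}(K)$.
\end{lemma}

\begin{proof}
The first two statements are clear. The other two hold because $f^{-1}(Z_X)$ is the union of the cores of the $\deg f$ tiles that $f$ maps onto $X$.
\end{proof}

\begin{lemma}\label{lmChain}
There is $C>0$ with the following property. Let $K$ be a continuum with $\diam K>C\Lambda^{-n}$, and let $\YY$ be the set of $n$-tiles whose cores meet $K$. Then $\bigcup_{Y\in\YY}\partial Y$ contains an arc made of $n$-edges whose diameter is at least $\diam K-C\Lambda^{-n}$. In particular, for a fixed nondegenerate continuum $K$, $\card\YY\to\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $K$ meets $W^{n+\kappa}(v)$, where $v\in\V^n$. If $C$ is large, then $K$ is not contained in this flower, so it meets its boundary. A boundary point lies outside $O^n$, and hence in the core of a tile of $\YY$.

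Thus $K$ is covered by the tiles in $\YY$ together with finitely many pairwise disjoint closed flowers, each of which meets both $K$ and a tile of $\YY$. The union of all these sets is connected. Two $n$-tiles meeting the same closed flower both contain its center. So $\bigcup\YY$ is connected, and therefore so is the graph $\bigcup_{Y\in\YY}\partial Y$. Every point of $K$ is at distance $\lesssim\Lambda^{-n}$ from a vertex of this graph, and the lemma follows.
\end{proof}

\begin{lemma}\label{lmNewVertex}\quad
\begin{enumerate}
\item[(i)] If $v\in\V^{k+1}\setminus\V^k$, then $W^{k+1+\kappa}(v)$ is covered by the cores of the at most two $k$-tiles containing $v$.
\item[(ii)] Each $x\in S^2\setminus\V$ lies in the core of a $k$-tile for infinitely many $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The flower is covered by the $k$-tiles containing $v$. Its image under $f^k$ lies in $W^\kappa(f^k(v))$, where $f^k(v)\in\V^1\setminus\V^0$. This set misses $O^0$ by the choice of $\kappa$.

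(ii) Otherwise, for all large $k$ there is $v_k\in\V^k$ with $x\in W^{k+\kappa}(v_k)$. By (i), $v_{k+1}\in\V^k$. Then $x\in W^{k+\kappa}(v_{k+1})$, so $v_{k+1}=v_k$. The flowers shrink to this vertex, and hence $x\in\V$.
\end{proof}

\begin{lemma}\label{lmBowenUpper}
If $\phi$ is metrizable for an iterate $F$ of $f$, then $\Cdim(S^2,d)\leq s(F,\phi)$.
\end{lemma}

\begin{proof}
Let $F=f^n$ and let $\varrho$ satisfy (\ref{eqMetrizable}). If $d(x,y)\leq t\,d(x,z)$, then
\[
k(x,y)\geq k(x,z)-\frac{\log t}{n\log\Lambda}-1 .
\]
Since $\phi$ is bounded and $\max\phi<0$, the metrics $\varrho$ and $d$ are quasisymmetrically equivalent.

For $X\in\X^{nk}$, Lemma~\ref{lmVisual}(i) gives $\diam_\varrho X\lesssim\exp(S_k\phi(x_X))$. The points $x_X$ are the preimages under $F^k$ of two fixed points. So for $s>s(F,\phi)$, (\ref{eqPressure}) shows that $\sum_{X\in\X^{nk}}(\diam_\varrho X)^s\to0$. Hence $(S^2,\varrho)$ has Hausdorff dimension at most $s$.
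\end{proof}

This proof does not use the invariance of $\CC$.

\subsection{Proof of Theorem~\ref{thmBowen}}

We treat separately the cases in which the moduli $M_n(p)$ do and do not become small.

\begin{prop}\label{propPotential}
If $\liminf_{n\to\infty}M_n(p)=0$, then there are an iterate $F$ of $f$ and a potential $\phi$, metrizable for $F$, with $s(F,\phi)<p$.
\end{prop}

\begin{proof}
Choose a large $n$ for which $M_n(p)$ is small, and let $\rho$ be extremal for $M_n(p)$. Put $F=f^n$, $\lambda=\Lambda^n$, and $\rho(Y)=\sum_{e\subseteq Y}\rho(e)$ for $Y\in\X^n$. The $\ell^p$-norm of $Y\mapsto\rho(Y)$ is $\lesssim M_n(p)$.

For each $0$-tile $X$, let $\chi_X\colon S^2\to[0,1]$ be a Lipschitz function equal to $1$ on the closed $2\delta$-neighborhood of $Z_X$ and to $0$ outside its $3\delta$-neighborhood. For $Y\in\X^n$, let $\chi_Y=\chi_{F(Y)}\circ F$ on $D_Y$ and $\chi_Y=0$ elsewhere. This function is Lipschitz, by Lemma~\ref{lmVisual}(ii) and because its support is compact in $D_Y$. For $\epsilon>0$, set
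\[
\psi=\epsilon+2\sum_{Y\in\X^n}\rho(Y)\chi_Y,\qquad \phi=\log\psi,\qquad \psi_k=\exp(S_k\phi).
\]
Each $D_Y$ contains at most one preimage under $F$ of a given point $x$, and no critical point of $F$. So by (\ref{eqOverlap}),
\[
\Bigl(\sum_{y\in F^{-1}(x)}\deg_F(y)\,\psi(y)^p\Bigr)^{1/p}\leq\epsilon(\deg F)^{1/p}+CM_n(p),
\]
with $C$ independent of $n$. We fix $n$, and then $\epsilon$, so that the right-hand side is at most $1/2$. Then $\epsilon\leq\psi\leq1/2$, and $P(F,p\phi)<0$ by (\ref{eqPressure}). It remains to show that $\phi$ is metrizable. From now on, constants may depend on $F$ and $\psi$.

Call $X\in\X^{nk}$ a \emph{tile of generation $k$}, and put $w(X)=\max_X\psi_k$. For $l\leq k$,
\begin{equation}\label{eqWeight}
w(X)\geq\bigl(\min\nolimits_X\psi_l\bigr)\,w(F^l(X)).
\end{equation}
Choose $k_1$ so that tiles of generation at least $k_1$ have diameter less than $\delta$, and let $c_1=\epsilon^{k_1}$.

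\smallskip
\emph{Claim.} If a finite family $\TT$ of tiles of arbitrary generations covers a continuum $K$ with $\diam K\geq\delta$, then $\sum_{X\in\TT}w(X)\geq c_1$.
\smallskip

This is clear if $\TT$ contains a tile of generation at most $k_1$. Otherwise we use induction on the largest generation in $\TT$. Let $\YY$ be the set of $n$-tiles whose cores meet $K$. As $n$ is large, Lemma~\ref{lmChain} gives $\sum_{Y\in\YY}\rho(Y)\geq1$, and $K$ lies in no $D_Y$.

For $Y\in\YY$, let $K_Y$ be a component of $K\cap\overline N_Y(\delta)$ that meets $Z_Y$. It reaches the boundary of $\overline N_Y(\delta)$, so $\diam F(K_Y)\geq\delta$. Let $\TT_Y$ consist of the tiles of $\TT$ meeting $K_Y$. For $X\in\TT_Y$ we have $\diam F(X)<\delta$. Since $X$ is connected, it lies in $\overline N_Y(2\delta)$, and thus $\psi\geq2\rho(Y)$ on $X$. The images of the tiles in $\TT_Y$ cover $F(K_Y)$. By (\ref{eqWeight}) and the induction hypothesis,
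\[
\sum_{X\in\TT_Y}w(X)\geq2\rho(Y)\,c_1 .
\]
By (\ref{eqOverlap}), each tile belongs to at most two of the families $\TT_Y$. Summing over $Y\in\YY$ proves the claim.

\smallskip
Define $\varrho(x,y)$ as the infimum of $\sum_{X\in\TT}w(X)$ over the finite families $\TT$ of tiles whose union is connected and contains $x$ and $y$. This is a pseudometric. Let $x\neq y$ and $k=k(x,y)$. By Lemma~\ref{lmVisual}(ii) and the Lipschitz continuity of $\phi$,
\begin{equation}\label{eqDistortion}
\psi_l(z)\asymp\psi_l(x)\qquad\text{whenever } d(x,z)\lesssim\lambda^{-l}.
\end{equation}
The points $x$ and $y$ lie in intersecting tiles of a generation differing from $k$ by a bounded amount. Hence $\varrho(x,y)\lesssim\psi_k(x)$.

For the converse, choose $A$ by Lemma~\ref{lmVisual}(iii) so that $\diam F^l(K)\geq\delta$ for each $l$ and each continuum $K$ with $\diam K\geq A\lambda^{-l}$. Take $l\geq k$, with $l-k$ bounded, such that $d(x,y)>A\lambda^{-l}$. If $\TT$ is as in the definition of $\varrho(x,y)$, then $\bigcup\TT$ contains a continuum $K\ni x$ with $A\lambda^{-l}\leq\diam K\leq2A\lambda^{-l}$.

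If $K$ meets a tile $X\in\TT$ of generation at most $l$, then $w(X)\gtrsim\psi_l(x)$ by (\ref{eqDistortion}). If not, each $X\in\TT$ meeting $K$ satisfies $w(X)\gtrsim\psi_l(x)\,w(F^l(X))$ by (\ref{eqWeight}) and (\ref{eqDistortion}), and the claim applies to $F^l(K)$. In both cases $\sum_{X\in\TT}w(X)\gtrsim\psi_l(x)\asymp\psi_k(x)$. So $\varrho$ is a metric satisfying (\ref{eqMetrizable}).
\end{proof}

\begin{prop}\label{propCurve}
If $\liminf_{n\to\infty}M_n(p)>0$, then there is a random curve in $S^2$ of diameter at least $\delta/2$ whose image has finite $p'$-energy.
\end{prop}

\begin{proof}
Write $q=p'$ and $M_n=M_n(p)$. There is an infinite set $I\subseteq\N$ such that $M_l\lesssim M_n$ for $n\in I$ and $l\leq n$. Indeed, if $(M_n)$ is bounded, all large $n$ will do. Otherwise, take the indices at which the sequence reaches a new maximum.

For a random arc $\alpha\in\Arcs_n$, put $j(e)=\Prob(e\subseteq\alpha)$. By the minimax theorem,
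\[
\frac1{M_n}=\max_{\rho\geq0,\,\|\rho\|_p\leq1}\ \min_\alpha\sum_{e}\rho(e)j(e)=\min_\alpha\|j\|_q ,
\]
where the minima are over all random arcs. For $n\in I$, let $\alpha_n$ be a minimizer, with associated function $j_n$.

Fix $k$ and $X\in\X^k$. Let $\nu_X$ be the largest number of non-overlapping subarcs of $\alpha_n$ that lie in $\overline N_X(2\delta)$ and join $\overline N_X(\delta)$ to the complement of $N_X(2\delta)$. The image of such a subarc under $f^k$ is an arc of diameter at least $\delta$. If $n-k$ is large, removing the incomplete edges at its ends leaves a member of $\Arcs_{n-k}$. So if $\rho$ is extremal for $M_{n-k}$, then
\[
\nu_X\leq\sum_{e\subseteq\alpha_n\cap D_X}\rho(f^k(e)).
\]
Since $f^k$ is injective on $D_X$, H\"older's inequality gives
\[
\Exp\,\nu_X\leq M_{n-k}\Bigl(\sum_{e\subseteq D_X}j_n(e)^q\Bigr)^{1/q}.
\]
By (\ref{eqOverlap}), for $n\in I$ with $n-k$ large,
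\begin{equation}\label{eqCrossings}
\sum_{X\in\X^k}(\Exp\,\nu_X)^q\leq2\,(M_{n-k}/M_n)^q\leq C,
\end{equation}
where $C$ is independent of $k$ and $n$.

Next we pass to a limit. Let $L_i(\alpha)$ be the largest number of non-overlapping subarcs of $\alpha$ of diameter at least $1/i$. If $k$ is large in terms of $i$, each such subarc meets the core of some $X\in\X^k$ and leaves $D_X$. So $L_i(\alpha_n)\leq\sum_X\nu_X$, and by (\ref{eqCrossings}) there are constants $B_i\geq1$ with $\Exp\,L_i(\alpha_n)\leq B_i$ for all $n\in I$. The variable $T_n=\sum_i2^{-i}L_i(\alpha_n)/B_i$ has mean at most $1$.

For each $i$, cut $\alpha_n$ into at most $2^iB_iT_n+1$ pieces of diameter at most $1/i$. Parametrize $\alpha_n$ by $[0,1]$ so that, for every $i$, each piece of the $i$-th cut takes time at least $2^{-i}/(2^iB_iT_n+1)$. The modulus of continuity of $\alpha_n$ is then controlled by $T_n$. By the Arzel\`a--Ascoli theorem, the laws of the $\alpha_n$ are tight in $C([0,1],S^2)$; this is the argument of \cite{AB99}.

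Let $\gamma$ be a subsequential limit in law. Then $\diam\gamma\geq\delta/2$. For all $k$ beyond a fixed bound, $\diam D_X<\delta/2$ for $X\in\X^k$, so $\nu_X\geq1$ whenever $\alpha_n$ meets $N_X(\delta)$. Meeting $N_X(\delta)$ is an open condition. Hence $\Prob(\gamma\cap Z_X\neq\emptyset)\leq\liminf\Exp\,\nu_X$ along the subsequence, and (\ref{eqCrossings}) completes the proof.
\end{proof}

\begin{prop}\label{propLower}
If there is a random continuum $K$ of diameter at least $\delta/2$ with finite $p'$-energy, then $\Cdim(S^2,d)\geq p$.
\end{prop}

\begin{proof}
Write $q=p'$. Suppose that $\varrho$ is quasisymmetrically equivalent to $d$ and that $(S^2,\varrho)$ has Hausdorff dimension less than $s$, where $s<p$. Given a small $\epsilon>0$, cover $S^2$ by finitely many nonempty open sets $U$ with $\sum(\diam_\varrho U)^s<\epsilon$.

By an \emph{$n$-piece} we mean the core of an $n$-tile or a flower $W^{n+\kappa}(v)$ with $v\in\V^n$. The $n$-pieces cover $S^2$. By Lemma~\ref{lmVisual}(i), each $U$ lies in a connected set $U'$ of comparable $d$-diameter. By Lemma~\ref{lmVisual}(ii), we can choose $n$ with $\Lambda^{-n}\asymp\diam_d U$ such that $\diam f^n(U')$ is below a fixed small constant.

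If $U'$ meets the core of $X\in\X^n$, then $U'\subseteq D_X$; so this happens for at most two tiles. If $U'$ meets $W^{n+\kappa}(v)$, then $f^n(U')$ lies in $W^0(f^n(v))$ and misses the other components of $O^0$; so this happens for at most one $v\in\V^n$. Thus $U$ is covered by at most three $n$-pieces, each of $\varrho$-diameter $\lesssim\diam_\varrho U$ by (Q1).

Collect all these pieces, discard repetitions, and keep only the largest flower at each vertex. We get a finite cover of $S^2$ by pieces $A$ whose diameters $r(A)=\diam_\varrho A$ satisfy $\sum_A r(A)^s\lesssim\epsilon$.

Put $j(A)=\Prob(K\cap A\neq\emptyset)$. Say that $A$ has \emph{rank} $k$ if it is the core of a $k$-tile or a flower centered at a point of $\V^{k+1}\setminus\V^k$. Flowers centered in $\V^0$ get rank $0$. A $k$-tile contains at most $\card\V^1$ points of $\V^{k+1}$. So Lemma~\ref{lmNewVertex}(i) and the finiteness of the energy give
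\[
\sum_{A\text{ of rank }k}j(A)^q\leq C\qquad\text{for all }k .
\]
By (Q2), a piece of rank $k$ has $r(A)\lesssim\min\{\Lambda^{-ak},\epsilon^{1/s}\}$.

Since $K$ is connected, $\diam_\varrho K\leq\sum_{A\cap K\neq\emptyset}r(A)$. The left-hand side is at least a constant $c>0$. Let $t=q(1-s/p)>0$. Young's inequality gives $jr=(jr^{t/q})\,r^{s/p}\leq j^qr^t+r^s$. Taking expectations, we obtain
\[
c\leq\sum_Aj(A)r(A)\lesssim\sum_{k=0}^\infty\min\{\Lambda^{-ak},\epsilon^{1/s}\}^t+\epsilon .
\]
The right-hand side tends to $0$ with $\epsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmBowen}]
If $p>\Cdim(S^2,d)$, then $\liminf M_n(p)=0$ by Propositions~\ref{propCurve} and~\ref{propLower}. So Proposition~\ref{propPotential} gives a metrizable potential with $s(F,\phi)<p$. The reverse inequality is Lemma~\ref{lmBowenUpper}.
\end{proof}

The same results give two implications that we record for later use. They hold for every sufficiently small choice of $\delta$ in Section~\ref{subsctConcepts}.

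\begin{cor}\label{corModulus}
Let $p>1$.
\begin{enumerate}
\item[(i)] If $\liminf_{n\to\infty}M_n(p)>0$, then $\Cdim(S^2,d)\geq p$.
\item[(ii)] If $p<\Cdim(S^2,d)$, then there is a random nondegenerate Peano continuum of finite $p'$-energy.
\end{enumerate}
\end{cor}

\section{Duality}\label{sctDuality}

In this section $f$ is, in addition, the expanding quotient of a carpet map $R$ with Julia set $J$. Since $G^n$ misses $\V$, we may also regard it as a subset of $J$, and then $G^n=R^{-n}(G^0)$.

\subsection{Capacities}

\begin{lemma}\label{lmCapLower}
If $q>1$ and $\capa_n^q(A_0,A_1)$ is bounded for some $A_0,A_1$, then $\Cdim(S^2,d)\geq q'$.
\end{lemma}

\begin{proof}
There is $c>0$ such that every continuum separating $A_0$ from $A_1$ has diameter at least $c$. We may assume $\delta\leq c$. Let $n$ be large and $u$ extremal for the capacity. For $t\in(0,1)$, consider the union of the $n$-edges that lie between a tile with $u\leq t$ and a tile with $u>t$. It separates $A_0$ from $A_1$. By the unicoherence of the sphere, so does one of its components. Hence it contains an arc of $\Arcs_n$.

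Let $\rho$ be extremal for $M_n(q')$. Integrating over $t$ gives
\[
1\leq\sum_{e\in\E^n}\rho(e)|\nabla u(e)|\leq M_n(q')\,\capa_n^q(A_0,A_1)^{1/q}.
\]
Now apply Corollary~\ref{corModulus}(i).
\end{proof}

\begin{lemma}\label{lmCapJulia}
$q_0(f)\leq\CdimAR(J)$.
\end{lemma}

\begin{proof}
Let $\varrho$ be an Ahlfors $Q$-regular metric on $J$ that is quasisymmetrically equivalent to the spherical metric. Cut $G^0$ into finitely many arcs, each lying in a disk $D$ that is centered in $J$ and whose double misses $\post R$. By Koebe's theorem and quasisymmetry, for each component $D'$ of $R^{-n}(D)$ the set $D'\cap J$ contains a $\varrho$-ball of radius $\gtrsim\diam_\varrho(D'\cap J)$. For fixed $D$ and $n$ these components are disjoint. So Ahlfors regularity gives
\[
\sum_{e\in\E^n}(\diam_\varrho e^*)^Q\lesssim1 .
\]

Take distinct points $z_0,z_1\in\pi^{-1}(S^2\setminus\V)$ and a $\varrho$-Lipschitz function $g$ on $J$ with $g=i$ near $z_i$. Let $A_i$ be a small closed Jordan region around $\pi(z_i)$. For large $n$, the function $u(X)=g(x_X)$ equals $i$ on the $n$-tiles meeting $A_i$, and $|\nabla u(e)|\lesssim\diam_\varrho e^*$. Hence $\capa_n^q(A_0,A_1)$ is bounded for each $q>Q$.
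\end{proof}

These two lemmas prove (\ref{eqDuality}). Since $\CdimAR(J)<2$, they also show that $\Cdim(S^2,d)>2$.

\subsection{Separating sets and proof of Theorem~\ref{thmCapacity}}

\begin{prop}\label{propSeparating}
If $2<p<\Cdim(S^2,d)$, then there is a random Peano continuum $L$ of finite $p'$-energy such that $S^2\setminus L$ is almost surely disconnected.
\end{prop}

\begin{proof}
Let $q=p'<2$, and let $K$ be given by Corollary~\ref{corModulus}(ii). We first show that almost surely $K$ contains at least two points of $\V$.

For a $0$-tile $X$, the domain $\pi^{-1}(D_X)$ is simply connected and misses $\post R$. The sets $\pi^{-1}(Z_Y)$, $Y\in\X^k$, are the images of the two compact sets $\pi^{-1}(Z_X)$ under the branches of $R^{-k}$ on these domains. By (R2),
\[
\sum_{Y\in\X^k}\bigl(\diam\pi^{-1}(Z_Y)\bigr)^p\lesssim\theta^{(p-2)k}.
\]
H\"older's inequality and the finiteness of the energy then show that
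\[
\sum_{k=0}^\infty\ \sum_{Y\in\X^k,\ Z_Y\cap K\neq\emptyset}\diam\pi^{-1}(Z_Y)
\]
has finite expectation. By Lemma~\ref{lmNewVertex}(ii), the sets in each tail of this series cover $\pi^{-1}(K\setminus\V)$. So almost surely $\pi^{-1}(K\setminus\V)$ has zero length, and $K\setminus\V$ contains no nondegenerate continuum. This forces $K\cap\V$ to have at least two points.

As $\V$ is countable, there are distinct $v,w\in\V$ that both lie in $K$ with positive probability. Let $K_1$ and $K_2$ be independent copies of $K$ conditioned on this event. The expected number of $k$-tiles whose cores meet both $K_1$ and $K_2$ is
\[
\sum_{X\in\X^k}\Prob(K_1\cap Z_X\neq\emptyset)^2 ,
\]
which is bounded in $k$ because $q<2$. If $K_1\cap K_2$ is connected, then it is a continuum containing $v$ and $w$, and this number of tiles tends to infinity by Lemma~\ref{lmChain}. By Fatou's lemma, $K_1\cap K_2$ is almost surely disconnected.

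By Janiszewski's theorem \cite[\S61]{Ku68}, the union of two continua with disconnected intersection separates the sphere. So $L=K_1\cup K_2$ has the required properties, by Lemma~\ref{lmStable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCapacity}]
Let $2<p<\Cdim(S^2,d)$ and let $L$ be as above. There are closed Jordan regions $B_0,B_1$, taken from a fixed countable neighborhood basis, that lie in different components of $S^2\setminus L$ with positive probability. Condition on this event. Let $u(X)$ be the probability that $x_X$ lies outside the component containing $B_0$. Then $|\nabla u(e)|\leq\Prob(L\cap e^*\neq\emptyset)$. Since $e^*$ lies in two cores, $\sum_{e\in\E^n}|\nabla u(e)|^{p'}$ is bounded in $n$.

If $A_i$ is a closed Jordan region in the interior of $B_i$, then $u=i$ on the $n$-tiles meeting $A_i$ for large $n$. Hence $q_0(f)\leq p'$. Letting $p$ increase to $\Cdim(S^2,d)$, which is finite, and using Lemma~\ref{lmCapLower}, we see that $q_0(f)$ is the conjugate exponent of $\Cdim(S^2,d)$. The remaining assertion is Lemma~\ref{lmCapJulia}.
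\end{proof}

\subsection{Maps without periodic curves}

The next result is purely topological. It is the only place where the absence of periodic curves enters.

\begin{prop}\label{propNet}
Assume that $f$ has no periodic curve. Let $L_0$ be a Peano continuum with $S^2\setminus L_0$ disconnected, and put
\[
L_{i+1}=L_i\cup f(L_i)\cup f^{-1}(L_i).
\]
Then the supremum of the diameters of the components of $S^2\setminus L_i$ tends to $0$.
\end{prop}

\begin{proof}
We may assume that no $L_i$ is the whole sphere. Each $L_i$ is compact and locally connected, since this property is preserved by finite unions and by images and preimages under branched coverings.

A \emph{small disk} is a closed Jordan region that contains at most one postcritical point and has none on its boundary. Each inessential curve bounds a small disk. The components of the preimage of a small disk are small disks.

\smallskip
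\emph{Step 1. Boundary curves of a compact set.} An essential curve splits $\post f$ into two parts. For a compact set $K$, let $\Pi(K)$ be the finite set of splittings given by essential curves disjoint from $K$. Two splittings \emph{cross} if each part of one meets each part of the other. Disjoint essential curves give splittings that do not cross, and they are isotopic if they give the same splitting.

A \emph{subsurface} is a compact region $N$, not necessarily connected, bounded by finitely many disjoint Jordan curves that miss $\post f$. Let $\Delta(N)$ be the set of isotopy classes of its essential boundary curves. We claim that $\Delta(N)$ consists precisely of the classes of the essential curves $\gamma\subseteq S^2\setminus N$ whose splitting crosses no member of $\Pi(N)$.

Boundary curves, pushed slightly off $N$, have this property. Conversely, let $\gamma$ have it, and let $\Omega$ be the component of $S^2\setminus N$ containing $\gamma$. The complement of $\Omega\setminus\post f$ consists of finitely many closed disks and points. Call such a component a \emph{block} if it meets $\post f$. If each side of $\gamma$ contained at least two blocks, then a curve in $\Omega\setminus\post f$ surrounding exactly one block from each side would give a crossing splitting. So one side of $\gamma$ contains a single block. This block is a disk, and $\gamma$ is isotopic to its boundary. The claim follows.

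In particular, $\Delta(N)$ is in bijection with the set of members of $\Pi(N)$ that cross no other member. So if $N\subseteq N'$ and $\Pi(N)=\Pi(N')$, then $\Delta(N')\subseteq\Delta(N)$, and equality holds by counting.

For a compact set $K\neq S^2$, all sufficiently small subsurface neighborhoods $N$ of $K$ satisfy $\Pi(N)=\Pi(K)$. So they all have the same set $\Delta(N)$, which we denote by $\Delta(K)$. If $K\subseteq K'$ and $\Pi(K)=\Pi(K')$, then $\Delta(K)=\Delta(K')$.

\smallskip
\emph{Step 2. $\Delta(L_i)=\emptyset$ for large $i$.} The finite sets $\Pi(L_i)$ decrease, so they are eventually constant. Since $L_i\subseteq f^{-1}(L_{i+1})\subseteq L_{i+2}$, for large $i$ we have
\[
\Delta(L_i)=\Delta(L_{i+1})=\Delta(f^{-1}(L_{i+1})).
\]
If $N$ is a small subsurface neighborhood of $L_{i+1}$, then $f^{-1}(N)$ is one of $f^{-1}(L_{i+1})$. Its essential boundary curves are components of preimages of essential boundary curves of $N$. So each class in the finite set $\Delta(L_i)$ is represented by a component of the preimage of a curve whose class is also in $\Delta(L_i)$. If $\Delta(L_i)$ were nonempty, following this relation would lead to a cycle, and hence to a periodic curve.

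\smallskip
\emph{Step 3. Separating the postcritical points.} Fix two components of $S^2\setminus L_0$. By Lemma~\ref{lmVisual}(iv), some iterate $f^b$ maps each of them onto $S^2$. Then $f^b(L_0)$ lies in no small disk $D$. Indeed, otherwise the component of $f^{-b}(D)$ containing $L_0$ would be a closed disk, and it would contain one of the two components.

Take $i\geq b$ with $\Delta(L_i)=\emptyset$, and let $K$ be the component of $L_i$ containing $f^b(L_0)$. It is a Peano continuum. We claim that each component of $S^2\setminus K$ contains at most one postcritical point. If not, join two postcritical points by an arc missing $K$. Choose a small subsurface neighborhood of $L_i$ whose component containing $K$ misses this arc. One of its boundary curves separates $K$ from the arc. This curve is inessential, so the side containing $K$ is a small disk. That is a contradiction.

\smallskip
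\emph{Step 4. Pulling back.} Since $K$ is a Peano continuum, its complementary components $\Omega$ are simply connected with locally connected boundaries, and only finitely many have diameter at least $\delta_0$ \cite[Chapter~VI]{Wh42}. If $\diam\Omega<\delta_0$, then the components of $f^{-n}(\Omega)$ have diameter $\lesssim\Lambda^{-n}$ by Lemma~\ref{lmVisual}(iii).

For each of the other components, Carath\'eodory's theorem gives a uniformly continuous homeomorphism $h$ of the unit disk onto $\Omega$. We choose $h(0)$ to be the postcritical point in $\Omega$ if there is one. The image of each radius is a union of a bounded number of arcs of diameter less than $\delta_0$. So its lifts under $f^n$ have diameter $\lesssim\Lambda^{-n}$. Each component of $f^{-n}(\Omega)$ contains exactly one preimage of $h(0)$ and is a union of such lifts starting there. So it also has diameter $\lesssim\Lambda^{-n}$.

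Since $f^{-n}(K)\subseteq L_{i+n}$, the proposition follows.
\end{proof}

\subsection{Moduli on the Julia set}

Throughout this subsection we assume that $f$ has no periodic curve. We fix $p$ with $2<p<\Cdim(S^2,d)$ and put $q=p'$. For $\epsilon>0$, let $\Gamma^\epsilon$ be the family of curves $\gamma$ in $J$ with $\diam_d\pi(\gamma)\geq\epsilon$.

\begin{lemma}\label{lmMacro}
For each $\epsilon>0$, the sequence $m_n^q(\Gamma^\epsilon)$ is bounded.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{propNet} to the random set of Proposition~\ref{propSeparating}. For some $i$, with positive probability all components of $S^2\setminus L_i$ have diameter less than $\epsilon/2$. Let $K$ be $L_i$ conditioned on this event. It has finite $q$-energy by Lemma~\ref{lmStable}. Put $\rho_n(e)=\Prob(K\cap e^*\neq\emptyset)$ for $e\in\E^n$. Then $\|\rho_n\|_q$ is bounded. Moreover, $K$ meets every connected set of diameter at least $\epsilon/2$, so
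\begin{equation}\label{eqGraphAdm}
\sum_{e^*\subseteq\beta}\rho_n(e)\geq1
\end{equation}
for every connected subgraph $\beta$ of $G^n$ with $\diam_d\beta\geq\epsilon/2$.

We transfer these weights to $\UU_n$. For each $U\in\UU_0$, fix a point $z_U\in U\setminus\post R$ and a path $\tau_U$ in $\Chat\setminus\post R$ from $z_U$ to a base vertex of $G^0$. For a component $V\in\UU_n$ of $R^{-n}(U)$, choose a preimage $z_V\in V$ of $z_U$. The lift of $\tau_U$ starting at $z_V$ ends at a vertex $x(V)$ of $G^n$. The map $V\mapsto x(V)$ is at most $(\card\UU_0)$-to-one.

Suppose that $V,V'\in\UU_n$ intersect. Their images under $R^n$ lie in a disk $D$ as in (R1), chosen from a fixed finite collection. Then $V\cup V'$ lies in one component of $R^{-n}(D)$, on which $R^n$ has bounded degree and at most one critical value. So $z_V$ is joined to $z_{V'}$ by a lift of one of finitely many fixed paths in $D\setminus\post R$. Consequently $x(V)$ is joined to $x(V')$ by a lift of one of finitely many fixed loops in $\Chat\setminus\post R$.

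Each face of $G^0$ contains just one point of $\post R$, so each of these loops is homotopic in $\Chat\setminus\post R$ to an edge loop in $G^0$. Hence the graph distance from $x(V)$ to $x(V')$ is at most a constant $C_1$. Let $\beta(V)$ be the ball of radius $C_1$ about $x(V)$ in $G^n$, and set
\[
\rho(V)=\sum_{e^*\subseteq\beta(V)}\rho_n(e).
\]
Each $\beta(V)$ has boundedly many edges, and each edge lies in boundedly many $\beta(V)$. So $\|\rho\|_q\lesssim\|\rho_n\|_q$.

For $\gamma\in\Gamma^\epsilon$, the union of the $\beta(V)$ with $V\cap\gamma\neq\emptyset$ is connected. By (R1) and (R2), the spherical diameter of $V\cup\{x(V)\}$ tends to $0$ uniformly as $n\to\infty$. So for large $n$ this union has $d$-diameter at least $\epsilon/2$, and $\rho$ is admissible by (\ref{eqGraphAdm}).
\end{proof}

It remains to control the curves that are large in $J$ but small in the quotient. Such curves run along the boundary of a Fatou component.

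\begin{lemma}\label{lmAllCurves}
For each $\eta>0$, the sequence $a_n=m_n^q(\Gamma_\eta)$ is bounded.
\end{lemma}

\begin{proof}
We may assume that all periodic Fatou components have diameter greater than $2\eta$. Let $\Omega$ be one of the finitely many Fatou components of diameter at least $\eta$. For large $b$, the component $R^b(\Omega)$ is periodic. In B\"ottcher coordinates, $R^b$ acts on $\overline\Omega$ as $z\mapsto z^m$, where $m\to\infty$ as $b\to\infty$.

By the Schoenflies theorem, extend the coordinate on $\overline\Omega$ to a homeomorphism of the sphere. Let $N_\Omega$ be the closed disk of radius $1+\tau$ in this coordinate. Cut the annulus $N_\Omega\setminus\Omega$ into $m$ equal closed sectors, and keep every second one, so that the kept sectors are pairwise disjoint. If $b$ is large and $\tau$ is small in terms of $b$, the following hold.
\begin{enumerate}
\item[(a)] Each curve of $\Gamma_\eta$ in $N_\Omega$ crosses at least $cm$ kept sectors, where $c>0$ is independent of $b$.
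\item[(b)] If a curve in $J$ lies in a sector and joins its radial sides, then its image under $R^b$ belongs to $\Gamma_\eta$.
\item[(c)] $R^b$ is at most $m$-to-one on a neighborhood of $N_\Omega$.
\end{enumerate}
Indeed, (a) follows from the uniform continuity of the coordinate. For (b), the image is close to $\partial R^b(\Omega)$ in the Hausdorff metric. For (c), note that $\overline\Omega$ is a component of $R^{-b}(R^b(\overline\Omega))$.

Let $\rho$ be extremal for $a_{n-b}$. Put $\tilde\rho(V)=\rho(R^b(V))/(cm)$ if $V\in\UU_n$ meets $N_\Omega$, and $\tilde\rho(V)=0$ otherwise. For large $n$, no $V$ meets two kept sectors. So by (a) and (b), $\tilde\rho$ is admissible for the curves of $\Gamma_\eta$ in $N_\Omega$. By (c),
\[
\|\tilde\rho\|_q\leq c^{-1}m^{1/q-1}a_{n-b}.
\]
Fix $b$ so large that the factors $c^{-1}m^{1/q-1}$, summed over the finitely many components $\Omega$, give at most $1/2$.

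There is $\epsilon>0$ such that each curve in $\Gamma_\eta\setminus\Gamma^\epsilon$ lies in one of the sets $N_\Omega$. To see this, note that a Hausdorff limit of curves of $\Gamma_\eta$ whose projections shrink to a point lies in a fiber of $\pi$ of diameter at least $\eta$. By subadditivity and Lemma~\ref{lmMacro}, we get $a_n\leq C+a_{n-b}/2$ for large $n$. So $(a_n)$ is bounded.
\end{proof}

\begin{lemma}\label{lmDecay}
For all $q_1>q$ and $\eta>0$, we have $m_n^{q_1}(\Gamma_\eta)\to0$.
\end{lemma}

\begin{proof}
The argument is a standard one; compare \cite[Section~3]{BK13}. We may assume $\eta\leq r/4$. For $V\in\UU_n$, let $\Gamma(V)$ be the family of curves of $\Gamma_\eta$ that meet $V$. We first show that
\begin{equation}\label{eqPoints}
\max_{V\in\UU_n}m_n^q(\Gamma(V))\to0 .
\end{equation}

Fix $l\in\N$ and $x\in J$. Let $B_k$ and $B'_k$ be the components containing $x$ of the preimages under $R^k$ of the disks of radii $3\eta$ and $\eta$ about $R^k(x)$. By (R1), we can choose $k_1<\dots<k_l$ with $\diam B_{k_1}<\eta$ and $\overline{B_{k_{i+1}}}\subseteq B'_{k_i}$. The compact sets $A_i=\overline{B_{k_i}}\setminus B'_{k_i}$ are pairwise disjoint. A curve of $\Gamma_\eta$ that meets $B'_{k_l}$ has, for each $i$, a subcurve in $A_i$ whose image under $R^{k_i}$ lies in $\Gamma_\eta$.

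Pull back an extremal weight for $a_{n-k_i}$ to the sets of $\UU_n$ meeting $A_i$, and divide by $l$. For large $n$ these $l$ weights have disjoint supports, and their sum is admissible for the curves of $\Gamma_\eta$ meeting $B'_{k_l}$. By (R1) and Lemma~\ref{lmAllCurves}, its norm is at most $Cl^{1/q-1}$, with $C$ independent of $x$ and $l$. Finitely many of the neighborhoods $B'_{k_l}$ cover $J$, and for large $n$ each $V\in\UU_n$ lies in one of them. Since $l$ is arbitrary, (\ref{eqPoints}) follows.

Now let $\rho$ be extremal for $a_n$, and let $t>0$. At most $Ct^{-q}$ sets $V$ have $\rho(V)>t$. For the curves that avoid all of them, $\min\{\rho,t\}$ is admissible, and its $\ell^{q_1}$-norm is at most $Ct^{1-q/q_1}$. By (\ref{eqPoints}) and subadditivity,
\[
\limsup_{n\to\infty}m_n^{q_1}(\Gamma_\eta)\leq Ct^{1-q/q_1}.
\]
Let $t\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmDuality} and the corollaries}

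\begin{proof}[Proof of Theorem~\ref{thmDuality}]
Inequality (\ref{eqDuality}) follows from Lemmas~\ref{lmCapLower} and~\ref{lmCapJulia}. Suppose that $f$ has no periodic curve. For each $p$ with $2<p<\Cdim(S^2,d)$, Lemma~\ref{lmDecay} and Theorem~\ref{thmCriterion} give $\CdimAR(J)\leq p'$. Letting $p$ increase to $\Cdim(S^2,d)$ gives equality in (\ref{eqDuality}). If there are only three postcritical points, then there are no essential curves at all.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corDichotomy}]
By \cite[Theorem~1.1]{Li15}, $f$ is asymptotically $h$-expansive exactly when it has no periodic critical points. In that case $f$ is conjugate to the rational map, and its visual sphere is quasisymmetric to the round sphere \cite[Theorems~11.1 and~18.1]{BM17}. So its conformal dimension is $2$. Otherwise $f$ is conjugate to the expanding quotient of a carpet map, as recalled in the introduction, and $\Cdim(S^2,d)>2$ by Theorem~\ref{thmCapacity}.
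\end{proof}

\begin{proof}[Proof of Corollary~\ref{corUnbounded}]
By \cite[Theorem~E]{PT21}, there are carpet maps of degree $4$ with $\CdimAR(J)$ arbitrarily close to $1$. Apply (\ref{eqDuality}) to their expanding quotients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corJulia}]
The sphere is covered by $2(\deg R)^n$ tiles of diameter $\lesssim\Lambda^{-n}$. So $\Cdim(S^2,d)\leq\log(\deg R)/\log\Lambda$ for each expansion factor $\Lambda$ of a visual metric. By (\ref{eqDuality}),
\[
\frac{1}{\CdimAR(J)}\leq1-\frac{\log\Lambda}{\log(\deg R)} .
\]
Now let $\Lambda\to\Lambda_0$.
\end{proof}

\begin{thebibliography}{GHMZ18}

\bibitem[AB99]{AB99} M.~Aizenman and A.~Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math.\ J.} 99 (1999).

\bibitem[BM17]{BM17} M.~Bonk and D.~Meyer, \emph{Expanding Thurston maps}, Math.\ Surveys Monogr.\ 225, Amer.\ Math.\ Soc., 2017.

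\bibitem[BK13]{BK13} M.~Bourdon and B.~Kleiner, Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups, \emph{Groups Geom.\ Dyn.} 7 (2013).

\bibitem[BK15]{BK15} M.~Bourdon and B.~Kleiner, Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces, \emph{Groups Geom.\ Dyn.} 9 (2015).

\bibitem[CP13]{CP13} M.~Carrasco Piaggio, On the conformal gauge of a compact metric space, \emph{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.} 46 (2013).

\bibitem[EB24]{EB24} S.~Eriksson-Bique, Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces, \emph{Ann.\ Fenn.\ Math.} 49 (2024); arXiv:2309.11447.

\bibitem[GHMZ18]{GHMZ18} Y.~Gao, P.~Ha\"issinsky, D.~Meyer, and J.~Zeng, Invariant Jordan curves of Sierpi\'nski carpet rational maps, \emph{Ergodic Theory Dynam.\ Systems} 38 (2018); arXiv:1511.02457.

\bibitem[GZZ17]{GZZ17} Y.~Gao, J.~Zeng, and S.~Zhao, A characterization of Sierpi\'nski carpet rational maps, \emph{Discrete Contin.\ Dyn.\ Syst.} 37 (2017).

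\bibitem[HP08]{HP08} P.~Ha\"issinsky and K.~Pilgrim, Thurston obstructions and Ahlfors regular conformal dimension, \emph{J.\ Math.\ Pures Appl.} 90 (2008).

\bibitem[HP09]{HP09} P.~Ha\"issinsky and K.~Pilgrim, Coarse expanding conformal dynamics, \emph{Ast\'erisque} 325 (2009).

\bibitem[HP14]{HP14} P.~Ha\"issinsky and K.~Pilgrim, Minimal Ahlfors regular conformal dimension of coarse expanding conformal dynamics on the sphere, \emph{Duke Math.\ J.} 163 (2014).

\bibitem[He01]{He01} J.~Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[KL04]{KL04} S.~Keith and T.~Laakso, Conformal Assouad dimension and modulus, \emph{Geom.\ Funct.\ Anal.} 14 (2004).

\bibitem[KBPT15]{KBPT15} D.~Kelleher, A.~Brzoska, H.~Panzo, and A.~Teplyaev, Dual graphs and modified Barlow--Bass resistance estimates for repeated barycentric subdivisions, arXiv:1505.03161.

\bibitem[Ku68]{Ku68} K.~Kuratowski, \emph{Topology}, Vol.~II, Academic Press, 1968.

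\bibitem[Kw20]{Kw20} J.~Kwapisz, Conformal dimension via $p$-resistance: Sierpi\'nski carpet, \emph{Ann.\ Acad.\ Sci.\ Fenn.\ Math.} 45 (2020).

\bibitem[Li15]{Li15} Z.~Li, Weak expansion properties and large deviation principles for expanding Thurston maps, \emph{Adv.\ Math.} 285 (2015); arXiv:1502.00153.

\bibitem[MT26]{MT26} J.~Miller and Y.~Tian, The conformal dimension of the Brownian sphere is two, arXiv:2603.24473.

\bibitem[Mi06]{Mi06} J.~Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ.\ Press, 2006.

\bibitem[Pa89]{Pa89} P.~Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, \emph{Ann.\ Acad.\ Sci.\ Fenn.\ Ser.\ A I Math.} 14 (1989).

\bibitem[PT21]{PT21} K.~Pilgrim and D.~Thurston, Ahlfors-regular conformal dimension and energies of graph maps, arXiv:2112.09041.

\bibitem[Ur94]{Ur94} M.~Urba\'nski, Rational functions with no recurrent critical points, \emph{Ergodic Theory Dynam.\ Systems} 14 (1994).

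\bibitem[Wh42]{Wh42} G.~T.~Whyburn, \emph{Analytic topology}, Amer.\ Math.\ Soc., 1942.

\end{thebibliography}

\end{document}
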